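# The exact Hausdorff measure of the spectrum of the Thue–Morse Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** For nonzero coupling, the spectrum of the Thue–Morse Hamiltonian is known to have Lebesgue measure zero and Hausdorff dimension one. We prove that it has positive and finite Hausdorff measure for the gauge $r\sqrt{\log(1/r)\log\log\log(1/r)}$, and we identify this measure explicitly, including its normalisation. We also show that the $\varepsilon$-neighbourhood of the spectrum has Lebesgue measure of order $(\log(1/\varepsilon))^{-1/2}$.

## 1. Introduction

Let $\omega_1\omega_2\cdots=abba\cdots$ be the fixed point of the substitution $a\mapsto ab$, $b\mapsto ba$. For $n\ge1$ put $v(n)=1$ if $\omega_n=a$ and $v(n)=-1$ if $\omega_n=b$, and put $v(1-n)=v(n)$. Let $\Sigma_\lambda$ be the spectrum of
$$(H_\lambda\psi)(n)=\psi(n+1)+\psi(n-1)+\lambda v(n)\psi(n)$$
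on $\ell^2(\mathbb Z)$. Throughout, $\lambda\neq0$ is real.

**Previous results.** The set $\Sigma_\lambda$ has Lebesgue measure zero [Be, BG]. Liu and Qu [LQ] proved that $\dim_H\Sigma_\lambda\ge \log 2/(140\log 2.1)$. The best previous result is the recent theorem of Liu and Lv [LL] that $\dim_H\Sigma_\lambda=1$ for every $\lambda$. Thus no power $r^s$ gives $\Sigma_\lambda$ positive and finite measure. We find a gauge that does.

For small $r>0$ put
$$\varphi(r)=r\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}.$$
Let $\mathcal H^\varphi(A)=\lim_{\delta\to0}\inf\sum_i\varphi(|J_i|)$, where the infimum is over countable covers of $A$ by intervals of length at most $\delta$.

**Theorem 1.** *Let $\lambda\ne0$.*

**(a)** *For every open interval $U$ that meets $\Sigma_\lambda$,*
$$0<\mathcal H^\varphi(\Sigma_\lambda\cap U)<\infty .$$

**(b)** *The following identity holds:*
$$\int_{\Sigma_\lambda}\frac{2|E|}{\sqrt{4E^2-(E^2-\lambda^2)^2}}\;d\mathcal H^\varphi(E)=\sqrt{2\log2}\;\log(1+\lambda^{-2}).$$

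**(c)** *There are $c_\lambda,C_\lambda>0$ such that, for all small $\varepsilon>0$,*
$$\frac{c_\lambda}{\sqrt{\log(1/\varepsilon)}}\le\big|\{E\in\mathbb R:\operatorname{dist}(E,\Sigma_\lambda)\le\varepsilon\}\big|\le\frac{C_\lambda}{\sqrt{\log(1/\varepsilon)}}.$$

**(d)** *As $\lambda\to0$, we have $\mathcal H^\varphi(\Sigma_\lambda)\sim\frac{4\sqrt{2\log2}}{\pi}\log\frac1{|\lambda|}$.*

Part (a) implies the dimension theorems of [LQ] and [LL], for every relatively open piece of the spectrum. It also shows that the measure of $\Sigma_\lambda$ for the gauge $r(\log\frac1r)^\gamma$ is zero when $\gamma\le\frac12$ and infinite when $\gamma>\frac12$. Theorem 4 below determines the $\mathcal H^\varphi$-measure of every Borel subset of $\Sigma_\lambda$.

**Method and credit.** The local cosine model for the trace polynomials comes from [LQ]. In [LL], the deviation from this model is described by mean-zero Birkhoff sums of the doubling map. The gauge $\varphi$, and its connection with stopped martingales, come from Makarov's work [M] on smooth measures such as Kahane's [K].

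Our main new ingredient is an explicit positive harmonic function built from the trace recursion, whose boundary measure is supported exactly on the spectrum (in a suitable coordinate). The densities of this measure form an exact martingale, and normal families give control of its increments. This handles the whole spectrum, including the energies with unbounded trace orbit found in [LQY].

**Conventions.** The upper half-plane is $\mathbb H$. For $w\in\mathbb H$ we write $y=\operatorname{Im}w$. For an open interval $J$ put $\Omega(J)=(\mathbb C\setminus\mathbb R)\cup J$. Constants $c,C>0$ may depend on $\lambda$; other dependence is shown by subscripts.

## 2. A measure on the spectrum

Let $h_n(E)$ be the trace of the transfer matrix over $\omega_1\cdots\omega_{2^n}$. We use two standard facts ([AP, Be]; see [LQ, §1]). First,
$$h_1=E^2-\lambda^2-2,\qquad h_2=(E^2-\lambda^2)^2-4E^2+2,\qquad h_{n+1}=h_{n-1}^2(h_n-2)+2\quad(n\ge2).$$
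Second, $\Sigma_\lambda$ is the closure of the set of zeros of all the $h_n$.

Put $\rho=\sqrt{1+\lambda^2}$ and $E(t)=|\rho+e^{it}|$ for real $t$. Define trigonometric polynomials of degree at most $2^n$ by
$$x_0=2\rho\cos t,\qquad s_0=2\rho\sin t,\qquad x_{n+1}=2-s_n^2,\qquad s_{n+1}=x_ns_n. \tag{1}$$
Then $h_{n+1}(\pm E(t))=x_n(t)$. Indeed, this is a direct computation for $n=0,1$, and $x_{n+2}-2=x_n^2(x_{n+1}-2)$.

Define the entire functions
$$z_n=\tfrac12(x_n-is_n),\qquad z_n^*=\tfrac12(x_n+is_n),\qquad u_n=z_nz_n^*-1 .$$
From (1),
$$u_0=\lambda^2,\qquad u_{n+1}=s_n^2u_n,\qquad z_{n+1}=z_n^2-u_n=1-is_nz_n. \tag{2}$$
In particular $x_n^2+s_n^2\ge4$ on $\mathbb R$. Zeros of $u_n$ are zeros of $s_n$, and zeros of $x_n$ or $s_n$ are zeros of $s_{n+1}$. Let $K$ be the closure of the set of zeros of all the $s_n$.

**Lemma 2.**

1. *The zeros of $x_n$ and $s_n$ are real and simple, and they interlace. Each function has $2^{n+1}$ zeros per period $2\pi$.*
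2. *For real $t$, the moduli of $x_n$, $s_n$ and $u_n$ at $t+iy$ are nondecreasing in $|y|$.*
3. *In $\mathbb H$ we have $|z_n|\ge e^{2^ny}$ and $|z_n^*|<|z_n|$.*
4. *If $s_n(t_0)=0$, then $|s_{k+1}(t_0+iy)|\ge2|s_k(t_0+iy)|$ for all $k\ge n$.*

*Proof.* Part 1 is clear for $n=0$. If it holds for $n$, then $s_{n+1}$ has $2^{n+2}$ simple real zeros per period. At these zeros $x_{n+1}$ is alternately equal to $2$ and at most $-2$. So $x_{n+1}$ vanishes between consecutive ones, and the degree bound leaves no further zeros.

By part 1, each function in part 2 is a constant times a product of factors $\sin\frac{w-a}2$ with $a$ real. Each factor has the stated monotonicity.

By interlacing, $z_n(t)$ winds $\pm2^n$ times around $0$ in one period. The sign is negative because $x_n(0)>0$, $s_n(0)=0$ and $s_n'(0)>0$. Hence $e^{i2^nw}z_n(w)$, which is a polynomial in $e^{iw}$, has no zeros in the closed unit disc. Its modulus is at least $1$ on the circle, and therefore in the disc. Likewise $z_n^*/z_n$ is holomorphic in the disc, nonconstant, and unimodular on the circle. This proves part 3.

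For part 4, note that $s_k(t_0)=0$ implies $|x_k(t_0+iy)|\ge|x_k(t_0)|\ge2$. ∎

On $\mathbb H$ define
$$g_n=\log|z_n|,\qquad q_n=\frac{u_n}{z_n^2}=\frac{z_n^*}{z_n}-\frac1{z_n^2}.$$
Then $g_n$ is harmonic, $g_n\ge2^ny$, and $|q_n|\le2$. By (2),
$$q_{n+1}=-q_n\Big(1-\frac1{z_{n+1}}\Big)^2,\qquad g_{n+1}=2g_n+\log|1-q_n|\le2g_n+\log3. \tag{3}$$
Using the principal logarithm, put
$$T_n=-\sum_{k>n}\operatorname{Log}\Big(1-\frac1{z_k}\Big),\qquad F=\log\frac\rho{|\lambda|}+T_0,\qquad G=\operatorname{Re}F.$$
The series converge locally uniformly in $\mathbb H$. Since $|q_0|=\lambda^2\rho^{-2}e^{-2y}$, equation (3) gives, for every $n$,
$$G=-\tfrac12\log|q_n|-y+\operatorname{Re}T_n=-\tfrac12\log|u_n|+g_n-y+\operatorname{Re}T_n. \tag{4}$$
Letting $n\to\infty$, we get
$$e^{-2G-2y}=\lim_n|q_n|=\lim_n|z_n^*/z_n|\le1. \tag{5}$$

Now $G$ is a harmonic function of $e^{iw}$ in the whole unit disc, with value $\log(\rho/|\lambda|)$ at the centre. Since $G\ge-y$, the minimum principle gives $G>0$. Thus $G$ is the Poisson integral of a positive $2\pi$-periodic measure $\mu=\lim_{y\downarrow0}G(t+iy)\,dt$. This measure is even, because $z_n(-\bar w)=\overline{z_n(w)}$. Its mass is
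$$\mu([0,2\pi))=\pi\log(1+\lambda^{-2}). \tag{6}$$

The Schwarz–Pick lemma, applied to $\log z_k$, gives $y|z_k'/z_k|\le g_k$. Therefore
$$y|T_n'|\le\sum_{k>n}\frac{g_k}{e^{g_k}-1}\le\sum_{k>n}e^{-g_k/2}. \tag{7}$$

**Lemma 3.** *The measure $\mu$ has no atoms, and $\operatorname{supp}\mu=K$. Moreover $\Sigma_\lambda=\{\pm E(t):t\in K\cap[0,\pi]\}$.*

*Proof.* By (7), $y|F'|\le C\log(2/y)$ for $y\le1$. So $G\le C\log^2(2/y)$ there, which excludes atoms.

Let $J$ be an open interval disjoint from $K$. The meromorphic function $z_n^*/z_n$ has modulus less than $1$ above the real axis and greater than $1$ below it. On $J$ it is unimodular and differs from $\pm1$. On $\Omega(J)$ it therefore omits the upper or the lower half of the unit circle. By Montel's theorem, a subsequence converges on $\Omega(J)$ to a meromorphic function, which is unimodular on $J$. By (5), $G$ extends continuously by $0$ to $J$. Hence $\mu(J)=0$.

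Conversely, suppose $s_n(t_0)=0$. For $k>n$ we have $z_k(t_0)=1$, so
$$-\log|1-1/z_k(t_0+iy)|\ge\log(1/y)-C_k\qquad(0<y\le1).$$
The negative terms in the series for $G$ have total size at most $\sum_ke^{-2^ky}\le C\log(2/y)$. Applying the displayed bound to a sufficiently large fixed number of terms gives $G(t_0+iy)\to\infty$ as $y\to0$. So $t_0\in\operatorname{supp}\mu$.

It follows that $K$ has no isolated points, so $K$ is also the closure of the set of zeros of the $x_n$. The $2^n$ zeros of $x_n$ in $(0,\pi)$ give, through $\pm E$, all $2^{n+1}$ zeros of $h_{n+1}$. This proves the last assertion. ∎

We shall prove the following identity.

**Theorem 4.** *Let $\kappa=\pi/\sqrt{2\log2}$. For every Borel set $A\subset K$,*
$$\mu(A)=\kappa\,\mathcal H^\varphi(A).$$

## 3. Local structure

For an interval $J$ write $X(J)=\mu(J)/|J|$. Suppose $J$ has midpoint $t_J$ and length $\ell\le1$. Put $w_J=t_J+i\ell$, and denote rescaled functions by
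$$\tilde f(\zeta)=f(t_J+\ell\zeta),\qquad \zeta=\xi+i\eta .$$
Thus $J$ becomes $[-\frac12,\frac12]$ and $w_J$ becomes $i$. Let $\mathcal B=\{|\xi|\le\frac12,\ 0<\eta\le1\}$. We say that $n$ is *$\Gamma$-adapted* to $J$ if
$$g_n(w_J)\le\Gamma\qquad\text{and}\qquad g_{n+k}(w_J)\ge2^k\quad\text{for all }k\ge0.$$

**Lemma 5.**

1. *If $g_n(w_J)\le\Gamma$, then $|\tilde x_{n+k}|,|\tilde s_{n+k}|\le C_{\Gamma,k,r}$ on $\{|\zeta|\le r\}$. Also, the zeros of $s_{n+k}$ in $J$ are at least $c_{\Gamma,k}|J|$ apart.*
2. *If $n$ is $\Gamma$-adapted to $J$, then $|\tilde T_n|\le C\log^2(2/\eta)$ on $\mathcal B$. For every interval $I\subset J$,*
$$\Big|X(I)+\frac1{2|I|}\int_I\log u_n\,dt\Big|\le C_\Gamma\frac{|J|}{|I|}. \tag{8}$$

*Proof.* Harnack's inequality bounds $\tilde g_n$ on the top side of the square $\{|\xi|,|\eta|\le r\}$. There $|\tilde x_n|,|\tilde s_n|\le2|\tilde z_n|$, and Lemma 2(2) extends the bound to the whole square. The recursion (1) handles the index $n+k$. Cauchy's estimate now bounds $\tilde x_{n+k}'$ on $[-\frac12,\frac12]$. Between two zeros of $s_{n+k}$, the function $x_{n+k}$ changes by at least $2$. This gives the separation.

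For part 2, Harnack's inequality gives $\tilde g_{n+k}\ge c2^k\eta$ on $\mathcal B$. So $\tilde T_n$ is bounded on the top of $\mathcal B$, and $\eta|\tilde T_n'|\le C\log(2/\eta)$ by (7). Integration gives the first bound.

Let $\tilde I$ be the rescaled copy of $I$. By Cauchy's theorem, $\lim_{\eta\downarrow0}\int_{\tilde I}\tilde T_n(\xi+i\eta)\,d\xi$ equals the integral of $\tilde T_n$ over the other three sides of the rectangle $\tilde I\times[0,1]$. This is $O(1)$. By part 1, $g_n=\frac12\log(1+u_n)$ is bounded on $J$. Since $\mu$ has no atoms, integrating (4) over $I+iy$ and letting $y\downarrow0$ gives (8). ∎

**Lemma 6.** *There is a constant $\Gamma_0$ such that every closed interval $J$ of length $\ell\le1$ has at least one of the following properties.*

- *(α) It contains an open interval of length $\ell/128$ disjoint from $K$.*
- *(β) There is an $n$ that is $\Gamma_0$-adapted to $J$ and for which $s_n$ has at least two zeros in $J$.*

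*Proof.* Suppose (α) fails. Then there is a least $r$ such that $s_r$ has at least two zeros in $J$, and $r\ge1$ because $\ell<\pi$. If $s_k$ has $N$ zeros in $J$, interlacing shows that $s_{k+1}$ has at most $2N+1$. So $s_{r+4}$ has at most $63$ zeros in $J$, and it has none in some open interval $J'\subset J$ of length $\ell/64$.

The functions $2-s_{r+1}^2=x_{r+2}$ and $2-s_{r+2}^2=x_{r+3}$ divide $s_{r+4}$. Hence $s_{r+1}$ and $s_{r+2}$ omit the values $\pm\sqrt2$ on $\Omega(J')$.

Suppose both had modulus greater than $2$ throughout the middle half of $J'$. By the identity
$$s_{k+2}=(2-s_k^2)s_{k+1}, \tag{9}$$
so would all later $s_k$, and (α) would hold. Thus one of them has modulus at most $2$ somewhere in the middle half.

Let $t_0\in J$ be a zero of $s_r$ and put $w=t_0+i\ell$. When $J'$ is rescaled to $(-1,1)$, the point $w$ lies in a fixed compact subset of $\Omega((-1,1))$. Montel's theorem therefore gives $\min(|s_{r+1}(w)|,|s_{r+2}(w)|)\le C$. By Lemma 2(4), $|s_r(w)|\le|s_{r+1}(w)|\le C$. Hence $g_{r+1}(w)\le C$, and Harnack's inequality gives $g_{r+1}(w_J)\le C$.

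We also have $|s_{r+1}(w)|\ge c$, with $c$ independent of $J$. Otherwise, by Lemma 5(1), a sequence of the rescaled functions $\tilde s_{r+1}$ would converge to an entire function with a nonreal zero. By Hurwitz's theorem the limit would vanish identically. This is impossible, since $J$ contains a zero of $x_{r+1}$, and there $|s_{r+1}|\ge2$.

By Lemma 2(4), there is now a constant $k_0$ with $|s_k(w)|\ge10$ for all $k\ge r+k_0$. For these $k$ put $a_k=\log(|s_k(w)|/2)\ge1$. By (9), $a_{k+2}\ge a_{k+1}+2a_k$, so $a_{r+k_0+k}\ge2^{k-1}$. Since $g_k(w)\ge a_k$, Harnack's inequality gives $g_{r+k_0+k}(w_J)\ge c2^k$.

Take $n=r+k_1$ with $k_1$ a sufficiently large constant. Then $g_{n+k}(w_J)\ge2^k$, and $g_n(w_J)$ is bounded by (3). ∎

**Lemma 7.** *There is an integer $b_0\ge2$ with the following property. If a closed interval $J$ with $|J|\le1$ is cut into $b_0$ equal closed pieces, then some piece $J'$ is disjoint from $K$ or satisfies $|X(J')-X(J)|\ge1$.*

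*Proof.* We choose a large integer $k$, then $\varepsilon<\min(1,c_{\Gamma_0,k})$, and then a large $b_0>512/\varepsilon$. Suppose every piece meets $K$. Then (α) fails for $J$ and for all its subintervals of length $\varepsilon|J|$.

Take $n$ as in (β) for $J$, and a zero $t_0\in J$ of $s_n$. Let $I\subset J$ be a closed interval of length $\varepsilon|J|$ containing $t_0$, and take $n'$ as in (β) for $I$. By Lemma 5(1), $s_{n+k}$ has only one zero in $I$, so $n'>n+k$. By (2), $u_{n'}$ vanishes at $t_0$ to order at least $2k$.

Factor $u_{n'}$ as a constant times $\prod_a\sin\frac{t-a}2$. Away from its zeros we get
$$\big(-\tfrac12\log u_{n'}\big)''(t)=\sum_a\frac1{8\sin^2\frac{t-a}2}\ge\frac k{|I|^2}\qquad(t\in I).$$
The distinct zeros of $u_{n'}$ in $I$ are at least $c_{\Gamma_0,0}|I|$ apart. So, for large $b_0$, there are three consecutive intervals $I_1,I_2,I_3\subset I$ of equal length at least $c'|I|$, each a union of pieces, that contain no zero of $u_{n'}$. Here $c'>0$ does not depend on $k$. Applying (8) with $I$ in the role of $J$, we obtain
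$$X(I_1)-2X(I_2)+X(I_3)\ge c'^2k-4C_{\Gamma_0}/c'.$$
Choose $k$ so that the right side is at least $4$. Then $|X(I_j)-X(J)|\ge1$ for some $j$, and the same holds for one of the pieces of $I_j$. ∎

## 4. The upper bound

Fix an integer $b\ge2$ and a half-open interval $I_0$ with $|I_0|\le1$. Cut $I_0$ repeatedly into $b$ equal *children*. Let $I_n(t)$ be the interval of generation $n$ containing $t$, and let $(\mathcal F_n)$ be the corresponding filtration. Let $\mathbb P$ be normalised Lebesgue measure on $I_0$, with expectation $\mathbb E$. Then $X_n(t)=X(I_n(t))$ is a $\mathbb P$-martingale.

**Lemma 8.** *Let $(Y_n)$ be an $(\mathcal F_n)$-martingale with values in $\{0\}\cup[1,\infty)$. Suppose that every interval of generation $n$ on which $Y_n>0$ has a child on which $Y_{n+1}\le Y_n-1$. Then the decreasing sets $A_n=\{Y_n>0\}$ satisfy*
$$\mathbb P(A_n)\le\frac{3bY_0}{\sqrt n},\qquad \mathcal H^\varphi\Big(\bigcap_nA_n\Big)\le C_bY_0|I_0|.$$

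*Proof. First bound.* For $\theta>0$ put $a_n=\mathbb E(1-e^{-\theta Y_n})$. The function $e^{-\theta d}-1+\theta d$ is nonnegative, and it is at least $\theta^2/2$ for $d\le-1$. Therefore
$$a_n-a_{n+1}\ge\frac{\theta^2}{2b}\,\mathbb E[e^{-\theta Y_n};A_n]=\frac{\theta^2}{2b}\big(\mathbb P(A_n)-a_n\big).$$
In particular $0\le a_n\le a_0\le\theta Y_0$. Summing over $n<N$ gives $N\,\mathbb P(A_N)\le(N+2b\theta^{-2})\theta Y_0$. Now take $\theta=N^{-1/2}$.

*Second bound.* Let $0<\theta\le1$, $a\ge1$ and $0\le a'\le a-1$. Then
$$\sinh\theta a'-\sinh\theta a-\theta(a'-a)\cosh\theta a=\theta^2\int_{a'}^a(r-a')\sinh\theta r\,dr .$$
Restricting the integral to $[a-\frac12,a]$ shows that this is at least $\frac{\theta^2}4\sinh\theta(a-\frac12)\ge\frac{\theta^2}{12}\sinh\theta a$. For all other $a'\ge0$ the left side is nonnegative, by convexity. Hence
$$e^{-\gamma n}\sinh\theta Y_n\ \text{ is a submartingale, where }\gamma=\theta^2/(25b). \tag{10}$$

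Put $L_k=\sqrt{2^k\log k}\,/(10b^{3/2})$ and fix a large $k_0$. Let $\tau$ be the first $n\ge2^{k_0}$ with $Y_n>L_{\lfloor\log_2n\rfloor}$. Put $M_k=\mathbb E[Y_{2^k};\tau\ge2^k]$. By optional stopping,
$$M_k-M_{k+1}=\mathbb E[Y_\tau;\,2^k\le\tau<2^{k+1}].$$

Let $k>k_0$. We always have $Y_{n+1}\le bY_n$, so $Y_{\tau\wedge2^{k+1}}\le bL_k$ on $\{\tau\ge2^k\}$. On this event apply (10) between the times $2^k$ and $\tau\wedge2^{k+1}$, and use $r\le\sinh r\le re^r$. This gives
$$M_k\le e^{\theta bL_k}\big(M_k-M_{k+1}+e^{-\gamma2^k}M_k\big).$$
Take $\theta=5\sqrt{b\,2^{-k}\log k}$, which is at most $1$ if $k_0$ is large. Then $\gamma2^k=\log k$ and $\theta bL_k=\frac12\log k$. Hence $M_{k+1}\le(1-k^{-1/2}+k^{-1})M_k$, and so $M_k=O(e^{-\sqrt k})$.

For large $n$, an interval $I$ of generation $n$ satisfies $\varphi(|I|)\le C_b|I|\sqrt{n\log\log n}$. Cover $\bigcap A_n$ by two families.

- The first consists of the stopped intervals $I_\tau$ with $\tau<2^k$. For these, $\varphi(|I_\tau|)\le C_b|I_\tau|Y_\tau$. Their total contribution is at most $C_bY_0|I_0|$.
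- The second consists of the intervals of generation $2^{k+1}$ in $A_{2^{k+1}}\cap\{\tau\ge2^k\}$. By the first bound, applied from time $2^k$, this set has probability at most $3b\,2^{-k/2}M_k$. Its contribution is at most $C_bM_k\sqrt{\log k}$, which tends to $0$.

Let $k\to\infty$ and then $k_0\to\infty$. ∎

**Proposition 9.** *For each $n\ge1$, the set $K\cap[0,\pi]$ is covered by at most $Cb_0^n$ intervals of total length at most $C/\sqrt n$. In particular $|K|=0$ and $\mu$ is singular. Moreover $\mathcal H^\varphi(A)\le C\mu(A)$ for every Borel set $A\subset K$.*

*Proof.* Take $b=b_0$. Call an interval *live* if its closure meets $K$, and suppose $I_0$ is live. Define a martingale $Y_n'$ by setting $Y_0'=1$ and dividing the mass of each live interval equally among its live children. Put $Y_n=b_0X_n+Y_n'$. Then $Y_n\ge1$ on live intervals and $Y_n=0$ on all others.

If a live interval has a child that is not live, then $Y$ drops by at least $1$ on that child. Otherwise $Y'$ does not change, and by Lemma 7 some child has $|X_{n+1}-X_n|\ge1$. Since the increments sum to zero, some child then has $X_{n+1}-X_n\le-1/b_0$. So Lemma 8 applies.

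Its first bound, used for finitely many $I_0$, gives the covering statement. Its second bound gives
$$\mathcal H^\varphi(K\cap I_0)\le C(\mu(I_0)+|I_0|).$$
Summing over disjoint intervals extends this inequality to open sets. The last assertion follows from outer regularity and $|K|=0$. ∎

## 5. Intervals of high density

**Lemma 10.** *Let $J_j$ be intervals with $|J_j|\le1$ and $X(J_j)\to\infty$.*

1. *Along a subsequence there are $4$-adapted indices $n=n_j$, and there are $\alpha\in[2,4]$ and $\beta\in\mathbb R$, such that for every $k\ge0$,*
$$\tilde z_{n+k}(\zeta)\to e^{-i2^k(\alpha\zeta+\beta)}\quad\text{locally uniformly in }\mathbb C.$$
2. *If $J_j'$ are intervals that meet $J_j$, and $|J_j'|/|J_j|$ is bounded away from $0$ and $\infty$, then $X(J_j')/X(J_j)\to1$.*

*Proof.* Write $w=w_{J_j}$. Since $\mu$ is periodic and locally finite, $|J_j|\to0$. The Poisson formula gives $G(w)\ge cX(J_j)$. So by (5), $\delta:=\lim_k|q_k(w)|$ tends to $0$ as $j\to\infty$.

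Let $n\ge0$ be the least index such that $g_k(w)>4$ for all $k>n$. We claim that, once $\delta\le\frac18$,
$$|q_k(w)|\le2\delta\qquad\text{for all }k\ge n. \tag{11}$$
This holds for large $k$. Suppose it holds for all $k>r$, where $r\ge n$. By (3), $g_{k+1}(w)\ge g_k(w)+3$ for $k>r$, so $\sum_{k>r}|z_k(w)|^{-1}<\frac1{50}$. By (3) again,
$$|q_r(w)|=\delta\prod_{k>r}|1-1/z_k(w)|^{-2}\le2\delta .$$
Descending induction proves (11).

Since $|q_0(w)|\ge c$, we have $n\ge1$ for large $j$. Minimality of $n$ then gives $g_n(w)\le4<g_{n+1}(w)=2g_n(w)+o(1)$. Also, (3) and (11) give $g_{k+1}(w)-\frac12\ge2\big(g_k(w)-\frac12\big)$ for $k\ge n$. So $n$ is $4$-adapted for large $j$.

By Lemma 5(1), along a subsequence $\tilde z_n$, $\tilde z_n^*$ and $\tilde u_n$ converge to entire functions $Z$, $Z^*$ and $ZZ^*-1$. By (11), the last of these vanishes at $i$. It therefore vanishes identically, by Hurwitz's theorem. Thus $\log|Z|$ is harmonic in $\mathbb C$, nonnegative in $\mathbb H$, and zero on $\mathbb R$. It must equal $\alpha\eta$, where $\alpha=\lim g_n(w)\in[2,4]$. This proves part 1 for $k=0$, and (2) gives it for all $k$.

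For part 2, pass to a further subsequence along which $\tilde G/G(w)$ converges to a positive harmonic function $h$ with $h(i)=1$. By adaptedness and Harnack's inequality, $\tilde g_n$ and $\tilde T_n$ are locally bounded in $\mathbb H$, uniformly in $j$. By (4),
$$h=\lim_j\frac{-\log|\tilde u_n|}{2G(w)} .$$
Lemma 2(2) shows that the harmonic function $-\partial_\eta h$ is nonnegative. If it were not identically zero, Harnack's inequality would give $-\partial_\eta h(i\eta)\ge c/\eta$ for $\eta\ge1$, contradicting $h>0$. So $h$ is a positive affine function of $\xi$, and hence $h\equiv1$.

The boundary measures of $\tilde G/G(w)$ therefore converge vaguely to Lebesgue measure. Every subsequence has a further subsequence with this property, so the convergence holds along the whole sequence. This implies part 2. ∎

Put $D(J)=1+|J|\,|F'(w_J)|$.

**Lemma 11.** *There is a constant $C$ with the following property. For every $m\ge2$ there is $X_*=X_*(m)$ such that, if $|J|\le1$ and $X(J)\ge X_*$, and $J'$ is chosen uniformly among the $b=2^m$ children of $J$, then always $X(J')\le2X(J)$, and*
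$$\mathbb E\,D(J')^4\le C+\frac Cb\,D(J)^4, \tag{12}$$
$$\Big|\,\|X(J')-X(J)\|_2-\frac\pi2\sqrt m\,\Big|\le C\big(D(J)+\log m\big). \tag{13}$$

*Proof.* Fix $m$. If no $X_*$ worked, there would be a sequence of counterexamples with $X(J_j)\to\infty$. So it suffices to prove the assertions for large $j$ along a subsequence as in Lemma 10(1), with $C$ independent of $m$ and of the sequence. The bound $X(J')\le2X(J)$ follows from Lemma 10(2). Write $D=D(J_j)$.

*Step 1: decomposition.* Let $\Phi=-\frac12\log\tilde u_n$, with a holomorphic branch on $\mathbb H$. On compact subsets of $\mathbb H$ we have $\tilde g_{n+k}\ge c2^k$. Hence, locally uniformly,
$$\tilde T_n\to T:=-\sum_{k\ge1}\operatorname{Log}\big(1-e^{i2^k(\alpha\zeta+\beta)}\big).$$
By (4),
$$\tilde F'-\Phi'\to-i\alpha+T'\qquad\text{locally uniformly in }\mathbb H. \tag{14}$$
In particular $|\Phi'(i)|\le CD$.

The sine factorisation of $u_n$ shows that $\Phi'$ maps $\mathbb H$ into $\mathbb H$, is real on $\mathbb R$, and has poles only at zeros of $\tilde s_n$. Since $\tilde s_n\to2\sin(\alpha\zeta+\beta)$, the set $\Lambda$ of poles in $[-1,1]$ has at most four points. The Nevanlinna representation reads
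$$\Phi'(\zeta)=\operatorname{Re}\Phi'(i)+\int\frac{1+a\zeta}{a-\zeta}\,d\nu(a),$$
where $\nu\ge0$ is carried by the poles and $\infty$, and has mass $\operatorname{Im}\Phi'(i)$. Consequently
$$|\Phi'(\zeta)|\le CD\Big(1+\sum_{a\in\Lambda}\frac1{|\zeta-a|}\Big)\qquad(\zeta\in\mathcal B). \tag{15}$$

*Step 2: proof of (12).* The points $w_{J'}$ rescale to $\zeta_r=\xi_r+i/b$, $1\le r\le b$, with spacing $1/b$. We have $D(J')=1+|\tilde F'(\zeta_r)|/b$. By (15), $\sum_r(|\Phi'(\zeta_r)|/b)^4\le CD^4$. By (14), it remains to bound the $L^4$ norm of $T'(\zeta_r)/b$ for uniformly chosen $r$.

Put $\gamma_k=2^k\alpha/b$ and $\theta_{k,r}=2^k(\alpha\xi_r+\beta)$. The $k$th term of $T'(\zeta_r)/b$ has modulus $\gamma_k/|e^{\gamma_k-i\theta_{k,r}}-1|$. For $k>m$ this is at most $e^{-\gamma_k/2}$. For $k\le m$ it is at most
$$\frac{C\gamma_k}{\gamma_k+\operatorname{dist}(\theta_{k,r},2\pi\mathbb Z)}.$$
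The numbers $\theta_{k,r}$ form a progression of step $\gamma_k$ in an interval of length at most $2^{k+2}$. So the fourth powers of these bounds sum over $r$ to at most $C2^k$, and the $k$th term has $L^4$ norm at most $C2^{(k-m)/4}$. Summing over $k$ proves (12).

*Step 3: proof of (13).* We work in $L^2[-\frac12,\frac12]$. Let $\Pi$ be the operator of averaging over the rescaled children. Put
$$p(\theta)=-\log|1-e^{i\theta}|=\sum_{r\ge1}\frac{\cos r\theta}r,\qquad p_k(\xi)=p\big(2^k(\alpha\xi+\beta)\big).$$
Integrate (4) over each child, as in the proof of Lemma 5. On $[-\frac12,\frac12]$ we have $\tilde g_n\to0$. The contour integrals of $\tilde T_n$ converge to those of $T$, by Lemma 5(2) and dominated convergence. The series for $T$ can be integrated term by term, since its $k$th term has a primitive of size $O(2^{-k})$ on $\overline{\mathbb H}$. As functions of the child, we therefore have
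$$X(J')=\Pi(\operatorname{Re}\Phi)+\sum_{k\ge1}\Pi p_k+o(1). \tag{16}$$

The norm in (13) is the standard deviation of (16). Integrating (15) gives
$$|\operatorname{Re}\Phi(\xi)-\operatorname{Re}\Phi(i)|\le CD\Big(1+\sum_{a\in\Lambda}\big|\log|\xi-a|\big|\Big).$$
So the first term of (16) has standard deviation at most $CD$.

Since $p$ has a bounded primitive, $|\int p_k|\le C2^{-k}$ and $|\Pi p_k|\le C2^{m-k}$. By Parseval's identity, $\|p(\cdot+h)-p\|^2_{L^2(0,2\pi)}\le C|h|$. This gives $\|p_k-\Pi p_k\|_2\le C2^{(k-m)/2}$ for $k\le m$. Finally $\|p_k\|_2\le C$. Thus $\sum_k\Pi p_k$ has mean $O(1)$, and
$$\Big\|\sum_{k\ge1}\Pi p_k-\sum_{\log_2m<k\le m}p_k\Big\|_2\le C\log m .$$

For $k\le l$, the $2\pi$-periodic function $p(\theta)p(2^{l-k}\theta)$ has bounded $L^1$ norm and mean
$$\frac12\sum_{r\ge1}\frac1{2^{l-k}r^2}=\frac{\pi^2}{12}\,2^{k-l}.$$
Hence $\int p_kp_l=\frac{\pi^2}{12}2^{k-l}+O(2^{-k})$. Since $\sum_{d\in\mathbb Z}2^{-|d|}=3$, summation gives
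$$\Big\|\sum_{\log_2m<k\le m}p_k\Big\|_2^2=\frac{\pi^2}4m+O(\log m).$$
This proves (13). ∎

## 6. The law of the iterated logarithm

We use the filtration of Section 4 with $b=2^m$, where $m$ is large, and assume $\mu(I_0)>0$. Let $\mathbb Q=\mu|_{I_0}/\mu(I_0)$. Under $\mathbb Q$, a child is chosen with conditional probability $X_{n+1}/(bX_n)$. Since $\mu$ is singular, $X_n\to\infty$ $\mathbb Q$-almost surely. Define
$$v_n=\mathbb E\big[(X_{n+1}-X_n)^2\mid\mathcal F_n\big],\qquad V_n=\sum_{k<n}v_k,\qquad D_n=D(I_n),$$
where $\mathbb E$ still refers to $\mathbb P$. Let $d_n$ be the maximum of $|X_{n+1}-X_n|$ over the children of $I_n$. All these quantities are $\mathcal F_n$-measurable.

**Lemma 12.** *For large $m$, the following hold $\mathbb Q$-almost surely:*
$$d_n=o(X_n),\qquad d_n=O(n^{1/3}),\qquad\limsup_n\Big|\sqrt{V_n/n}-\frac\pi2\sqrt m\Big|\le C\log m .$$
*In particular $V_n$ is eventually comparable to $n$.*

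*Proof.* The first assertion follows from Lemma 10(2).

Fix $N$. For $n\ge N$ let $\mathcal G_n$ be the event that $X_k\ge X_*$ for all $N\le k\le n$. The union over $N$ of the events $\bigcap_n\mathcal G_n$ has full $\mathbb Q$-measure, so it suffices to argue on one of them.

On $\mathcal G_n$ the transition probabilities of $\mathbb Q$ are at most $2/b$. For large $b$, (12) gives
$$\mathbb E_{\mathbb Q}[D_{n+1}^4\mid\mathcal F_n]\le C+\tfrac14D_n^4\qquad\text{on }\mathcal G_n .$$
Hence $\sup_n\mathbb E_{\mathbb Q}[D_{n+1}^4;\mathcal G_n]<\infty$. By the Borel–Cantelli lemma, $D_n=O(n^{1/3})$ almost surely on $\bigcap\mathcal G_n$. There $d_n\le\sqrt{bv_n}\le C_bD_n$ by (13), which gives the second assertion.

By Jensen's inequality, $\mathbb E_{\mathbb Q}[D_{n+1}^2\mid\mathcal F_n]\le C+\frac12D_n^2$ on $\mathcal G_n$. The martingale differences
$$\mathbf 1_{\mathcal G_n}\big(D_{n+1}^2-\mathbb E_{\mathbb Q}[D_{n+1}^2\mid\mathcal F_n]\big)$$
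are bounded in $L^2(\mathbb Q)$, so their partial sums are $o(n)$ almost surely. On $\bigcap\mathcal G_n$ we get
$$\sum_{k\le n}D_k^2\le Cn+\tfrac12\sum_{k<n}D_k^2+o(n).$$
Thus $\limsup\frac1n\sum_{k\le n}D_k^2\le2C$, with $C$ independent of $m$. The third assertion follows from (13) and Minkowski's inequality. ∎

We use the following theorem of Stout [S]. *Let $M_n=\sum_{k\le n}\Delta_k$ be a martingale with $\sigma_n^2=\sum_{k\le n}\mathbb E[\Delta_k^2\mid\mathcal F_{k-1}]\to\infty$ almost surely. Suppose $|\Delta_n|$ is bounded by an $\mathcal F_{n-1}$-measurable variable that is almost surely $o(\sigma_n/\sqrt{\log\log\sigma_n^2})$. Then $\limsup M_n/\sqrt{2\sigma_n^2\log\log\sigma_n^2}=1$ almost surely.*

**Lemma 13.** *For large $m$,*
$$\limsup_n\frac{X_n}{\sqrt{2V_n\log\log V_n}}=1\qquad\mathbb Q\text{-almost surely}. \tag{17}$$
*Moreover $\liminf_n\sqrt n\;\mathbb P(X_n>0)>0$.*

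*Proof. Lower bound in (17).* Under $\mathbb Q$, the increment $X_{n+1}-X_n$ has conditional mean $v_n/X_n\ge0$. Its conditional variance is $v_n(1+o(1))$, because $v_n\le d_n^2$ and $d_n=o(X_n)$. So $M_n=X_n-X_0-\sum_{k<n}v_k/X_k$ is a $\mathbb Q$-martingale with $|M_{n+1}-M_n|\le2d_n$ and $\sigma_n^2\sim V_n$. By Lemma 12, Stout's theorem applies. Since $X_n\ge M_n$, the lower bound follows.

*A maximal inequality.* Let $S(r)=\sinh(r)/r$, so that $0\le(\log S)'\le1$ for $r\ge0$. Fix $\varepsilon\in(0,1)$, $N$ and $\theta>0$. Let $\tau$ be the first $n\ge N$ with $d_n>\varepsilon X_n$ or $\theta d_n>\varepsilon$.

For $N\le n<\tau$ and $r$ between $X_n$ and $X_{n+1}$, we have $\sinh\theta r\le e^{2\varepsilon}\sinh\theta X_n$. Taylor's formula therefore gives
$$\mathbb E_{\mathbb Q}[S(\theta X_{n+1})\mid\mathcal F_n]=\frac{\mathbb E[\sinh\theta X_{n+1}\mid\mathcal F_n]}{\theta X_n}\le\big(1+\tfrac12e^{2\varepsilon}\theta^2v_n\big)S(\theta X_n).$$
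So $W_n=S(\theta X_n)\exp(-\frac12e^{2\varepsilon}\theta^2V_n)$, started at $N$ and stopped at $\tau$, is a positive $\mathbb Q$-supermartingale. For small $\theta$ we have $W_N\le2$, and then
$$\mathbb Q\big(W_n\ge a\text{ for some }n\text{ with }N\le n\le\tau\big)\le2/a. \tag{18}$$

*Upper bound in (17).* Put $r_j=(1+\varepsilon)^j$ and $\theta_j=\sqrt{2\log j/r_j}$. Apply (18) with $\theta=\theta_j$ and $a=j^{1+\varepsilon}$. Almost surely, for every $N$, only finitely many of these events occur.

At a typical point, choose $N$ such that $d_n\le\varepsilon X_n$ for all $n\ge N$. Let $n$ be large, and let $j$ satisfy $r_{j-1}<V_n\le r_j$. By Lemma 12, $n=O(r_j)$ and $\theta_j\max_{k\le n}d_k\to0$, so $n<\tau$. It follows that
$$S(\theta_jX_n)\le j^{1+\varepsilon+e^{2\varepsilon}}.$$
Now $\log S(r)\sim r$ as $r\to\infty$, and $\log j\sim\log\log V_n$. So the upper limit in (17) is at most $1+O(\varepsilon)$. Let $\varepsilon\to0$ along a sequence.

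*The last assertion.* By Lemma 12 we can choose $N$ and $L$ such that, with $\mathbb Q$-probability at least $\frac34$,
$$d_k\le X_k/2,\qquad d_k\le Lk^{1/3},\qquad V_k\le Lk\qquad\text{for all }k\ge N.$$
Apply (18) with $\varepsilon=\frac12$, $\theta=n^{-1/2}$ and $a=8$. For large $n$ we have $\tau>n$ on the event above. We conclude that $\mathbb Q(X_n\le L'\sqrt n)\ge\frac12$, with $L'$ independent of $n$. Since $d\mathbb Q=(X_n/X_0)\,d\mathbb P$ on $\mathcal F_n$, this gives $\mathbb P(X_n>0)\ge X_0/(2L'\sqrt n)$. ∎

## 7. Proofs of the theorems

*Proof of Theorem 4.* Define
$$\Theta(t)=\limsup_{J\ni t,\ |J|\to0}\frac{\mu(J)}{\varphi(|J|)},$$
where $J$ runs over all intervals containing $t$.

Fix $I_0$ and $m$ as in Section 6, and take a $\mathbb Q$-typical point $t$. Suppose $t\in J$ and $|I_{n+1}|<|J|\le|I_n|$. As $n\to\infty$, Lemma 10(2) gives $X(J)/X_n(t)\to1$, uniformly in such $J$. Also
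$$\varphi(|J|)/|J|\sim\sqrt{m\log2\cdot n\log\log n}.$$
Since $\sqrt{2/(m\log2)}\cdot\frac\pi2\sqrt m=\kappa$, Lemmas 12 and 13 give
$$|\Theta(t)-\kappa|\le C\,\frac{\log m}{\sqrt m}.$$
The function $\Theta$ does not depend on $m$. Letting $m\to\infty$ shows that $\Theta=\kappa$ $\mu$-almost everywhere.

By Proposition 9, every $\mu$-null subset of $K$ is $\mathcal H^\varphi$-null. So we may assume that $A$ is bounded and that $\Theta=\kappa$ on $A$. Fix $\varepsilon\in(0,\kappa)$.

Let $A_r$ be the set of $t\in A$ such that $\mu(J)\le(\kappa+\varepsilon)\varphi(|J|)$ for all $J\ni t$ with $|J|\le r$. Summing over any sufficiently fine cover of $A_r$ gives $\mu(A_r)\le(\kappa+\varepsilon)\mathcal H^\varphi(A)$. The sets $A_r$ increase to $A$ as $r\downarrow0$. Hence $\mu(A)\le(\kappa+\varepsilon)\mathcal H^\varphi(A)$.

Conversely, let $U\supset A$ be open and let $\delta>0$ be small. On the line, the Vitali covering theorem for intervals holds for every Radon measure. It provides disjoint intervals $J_i\subset U$ that cover $\mu$-almost all of $A$ and satisfy
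$$|J_i|\le\delta,\qquad\mu(J_i)\ge(\kappa-\varepsilon)\varphi(|J_i|).$$
The uncovered part of $A$ is $\mathcal H^\varphi$-null by Proposition 9, and $\sum_i\varphi(|J_i|)\le\mu(U)/(\kappa-\varepsilon)$. Letting $\delta\to0$ and shrinking $U$ gives $(\kappa-\varepsilon)\mathcal H^\varphi(A)\le\mu(A)$. Now let $\varepsilon\to0$. ∎

*Proof of Theorem 1.* The map $E$ is $1$-Lipschitz, and it is a diffeomorphism from $(0,\pi)$ onto $(\rho-1,\rho+1)$. Since $s_0^2=2-h_2(E)$,
$$|E'(t)|=\frac{\rho\sin t}{E}=\frac{\sqrt{4E^2-(E^2-\lambda^2)^2}}{2E}\qquad(0<t<\pi).$$
For every $a>0$ we have $\varphi(ar)/\varphi(r)\to a$ as $r\to0$. So an $a$-Lipschitz map multiplies $\mathcal H^\varphi$ by at most $a$. Apply this to $E$ and $E^{-1}$ on short intervals, and use Theorem 4. This gives
$$\mathcal H^\varphi(E(A))=\frac1\kappa\int_A|E'|\,d\mu\qquad\text{for Borel }A\subset K\cap[0,\pi]. \tag{19}$$
The same formula holds for $-E$.

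**(a)** This follows from (19), because $\mu$ is locally finite and nonatomic with support $K$ (Lemma 3).

**(b)** By (19), the integral equals $2\mu([0,\pi])/\kappa$. By (6) and the evenness of $\mu$, this is $\sqrt{2\log2}\,\log(1+\lambda^{-2})$.

**(c)** By Proposition 9, $\Sigma_\lambda$ is covered by at most $Cb_0^n$ intervals of total length at most $C/\sqrt n$. Its $\varepsilon$-neighbourhood therefore has measure at most $C/\sqrt n+C\varepsilon b_0^n$. Taking $n=\lfloor\frac12\log_{b_0}(1/\varepsilon)\rfloor$ gives the upper bound.

For the lower bound, fix $b$ as in Section 6, and fix $I_0$ with closure in $(0,\pi)$ and $\mu(I_0)>0$. The set $E(\{X_n>0\})$ lies within distance $b^{-n}$ of $\Sigma_\lambda$. By Lemma 13, its measure is at least $c/\sqrt n$ for large $n$. Take $n=\lceil\log_b(1/\varepsilon)\rceil$.

**(d)** By Lemma 2(3), $T_0$ is locally bounded in $\mathbb H$, uniformly in $\lambda$. Thus $G/\log(1/|\lambda|)\to1$ as $\lambda\to0$, and $\mu/\log(1/|\lambda|)$ converges vaguely to Lebesgue measure. Also $|E'|\le1$, and $|E'(t)|\to\sin(t/2)$ locally uniformly on $[0,\pi)$. By (19),
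$$\frac{\mathcal H^\varphi(\Sigma_\lambda)}{\log(1/|\lambda|)}\longrightarrow\frac2\kappa\int_0^\pi\sin\frac t2\,dt=\frac{4\sqrt{2\log2}}\pi .\qquad∎$$

## References

[AP] F. Axel and J. Peyrière, Spectrum and extended states in a harmonic chain with controlled disorder: effects of the Thue–Morse symmetry, *J. Stat. Phys.* 57 (1989), 1013–1047.

[Be] J. Bellissard, Spectral properties of Schrödinger's operator with a Thue–Morse potential, in *Number Theory and Physics (Les Houches, 1989)*, Springer, 1990, 140–150.

[BG] A. Bovier and J.-M. Ghez, Spectral properties of one-dimensional Schrödinger operators with potentials generated by substitutions, *Comm. Math. Phys.* 158 (1993), 45–66.

[K] J.-P. Kahane, Trois notes sur les ensembles parfaits linéaires, *Enseign. Math.* 15 (1969), 185–192.

[LL] Q. Liu and Y. Lv, The Hausdorff dimension of the spectrum of the Thue–Morse Hamiltonian, arXiv:2609.12782 (2026).

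[LQ] Q. Liu and Y. Qu, On the Hausdorff dimension of the spectrum of the Thue–Morse Hamiltonian, *Comm. Math. Phys.* 338 (2015), 867–891; arXiv:1410.1856.

[LQY] Q. Liu, Y. Qu and X. Yao, Unbounded trace orbits of Thue–Morse Hamiltonian, *J. Stat. Phys.* 166 (2017), 1509–1557.

[M] N. G. Makarov, Smooth measures and the law of the iterated logarithm, *Math. USSR-Izv.* 34 (1990), 455–463.

[S] W. F. Stout, A martingale analogue of Kolmogorov's law of the iterated logarithm, *Z. Wahrscheinlichkeitstheorie verw. Gebiete* 15 (1970), 279–290.
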